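\documentclass[12pt]{amsart}

\usepackage[left=1in, right=1in, top=.9in, bottom=.9in]{geometry}
\usepackage{amsmath, amssymb, amsthm, enumerate}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\wt}{\widetilde}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title[Exotic free actions on the K3 surface]{Exotic free actions on the standard K3 surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every smooth free action of a non-trivial finite group on the K3 surface has infinitely many \emph{exotic copies}: actions on the same smooth manifold which are conjugate to it by homeomorphisms, but not to each other by diffeomorphisms. In particular, the Enriques surface has infinitely many smooth structures whose universal cover is the standard K3 surface. All but one of them admit no Einstein metric, so the existence of an Einstein metric does not pass from a closed $4$--manifold to its free quotients. We also find infinitely many exotic copies of every free anti-symplectic involution on a closed, simply--connected $4$--manifold with $b_2^+\equiv 3 \bmod 4$. The actions are obtained by equivariant sums with one building block, a $\Z_2$--construction derived from the period two symmetry of the figure-eight knot, and they are distinguished by the degree in Real Seiberg--Witten theory.
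\end{abstract}

\maketitle

\section{Introduction}

A basic problem about a geometric manifold is whether all of its finite symmetries are geometric. For free actions, this asks how much the smooth structure of a manifold knows about the smooth structures of its quotients. We say that a smooth action of a finite group on $M$ has \emph{infinitely many exotic copies} if there is an infinite family of smooth actions on $M$, each conjugate to the given one by a homeomorphism, no two of which are conjugate by a diffeomorphism, even after an automorphism of the group. The smooth structure of $M$ is held fixed here.

In dimension four, the K3 surface is a natural test case, because its geometric quotients are completely understood. Hitchin \cite{Hitchin} showed that a closed Einstein $4$--manifold with $2e=3|\sigma|$ is either flat, a K3 surface, an Enriques surface, or the quotient of an Enriques surface by a free anti-holomorphic involution. All Enriques surfaces are diffeomorphic \cite[Chapter VIII]{BHPV}. This leads to two questions. Is every smooth free involution of the K3 surface conjugate to the Enriques involution? More generally, must a closed $4$--manifold with an Einstein finite cover itself admit an Einstein metric? As far as we know, both have remained open. We answer both in the negative.

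\begin{theorem}\label{thm:K3}
Every smooth free action of a non-trivial finite group on the K3 surface has infinitely many exotic copies. In particular, there are pairwise non-diffeomorphic smooth manifolds $Z_0,Z_1,Z_2,\dots$, where $Z_0$ is the Enriques surface, such that each $Z_n$ is homeomorphic to $Z_0$ and has universal cover diffeomorphic to the K3 surface.
\end{theorem}

\begin{corollary}\label{cor:Einstein}
For $n\geq 1$, the manifold $Z_n$ admits neither an Einstein metric nor a complex structure, although its double cover admits a Ricci-flat K\"ahler metric.
\end{corollary}

The same phenomenon occurs throughout a large part of the symplectic geography. The next theorem applies to the symplectic $\Z_2$--constructions of \cite{BSS1, AM} which have order two $\pi_1$ and odd $b_2^+$, and gives each of them infinitely many smooth structures with a common universal cover.

\begin{theorem}\label{thm:symplectic}
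Let $M$ be a closed, simply--connected, symplectic $4$--manifold with $b_2^+(M)\equiv 3\bmod 4$. Then every free anti-symplectic involution of $M$ has infinitely many exotic copies.
\end{theorem}

Our last result allows fixed points. Its hypothesis uses the integer $\delta(M,\iota)$ of Definition \ref{def:delta}, which is non-zero exactly when some Real Seiberg--Witten degree of $(M,\iota)$ is non-zero.

\begin{theorem}\label{thm:fixed}
Let $\iota$ be an orientation-preserving involution of a closed, oriented $4$--manifold $M$, whose fixed set is a surface with simply--connected complement. If $\delta(M,\iota)\neq 0$, then $\iota$ has infinitely many exotic copies.
\end{theorem}

\subsubsection*{Our contribution} Exotic smooth structures on the Enriques surface go back to Okonek \cite{Okonek}, but the universal covers of his examples are exotic as well. Ue \cite{Ue} found infinite families of exotic free actions on connected sums whose Seiberg--Witten invariants vanish. Wang's vanishing theorem \cite{Wang} can separate a holomorphic free involution from an anti-holomorphic one on a surface of general type, but it does not apply to K3. To our knowledge, Theorem \ref{thm:K3} gives the first exotic free action on K3, and the first infinite family of exotic free actions on a simply--connected manifold with non-zero Seiberg--Witten invariants.

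More is known for actions with a fixed surface. Fintushel, Stern and Sunukjian \cite{FSS} gave infinite exotic families on irreducible manifolds, and Baraglia \cite{Baraglia2} recently gave exotic branched covering actions on K3. Closest to this paper is the work of Miyazawa \cite{Miyazawa}, who changes an involution by summing its branch set with the roll spin of the pretzel knot $P(-2,3,7)$. This adds to the ambient manifold a homotopy $4$--sphere which is not known to be standard, though it is absorbed by $\CPb$ \cite{HKM}. For that reason the resulting exotic involutions have been confined to blow-ups \cite{Baraglia1} and, in recent work of Jo and Tagliente \cite{JT}, to non-spin manifolds. Theorem \ref{thm:fixed} is the existence statement of \cite[Theorem 1.1]{JT} with the non-spin hypothesis removed. We do not decide whether Miyazawa's homotopy sphere is standard. Instead, we replace it by a different block, which every $4$--manifold absorbs.

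\subsubsection*{Methods} Our construction resembles the one which Arabadji and Morgan \cite{AM}, building on Baykur, Stipsicz and Szab\'o \cite{BSS1}, used for the geography of even $4$--manifolds. One assembles a simply--connected manifold with a free involution by equivariant sums, using a double whose two halves are exchanged, and then tracks whether the spin structure descends. In their work the double is designed to be a minimal symplectic manifold. Ours is designed to disappear once the involution is forgotten. It is the product $Y\times S^1$, where $Y$ is a surgery on the figure-eight knot, and we sum it in along an invariant circle whose complement is the exterior of a twist-roll spun figure-eight knot. A theorem of Naylor and Schwartz \cite{NS} then shows that the sum does not change the ambient manifold.

The sum does change the involution. On K3 the spin structure never descends to the quotient, and this is what makes it a Real spin structure, with a non-zero degree. Each sum multiplies that degree by three. The degree, the computation from which the factor of three comes, and the idea of inserting a piece whose fundamental group collapses along a loop of order two, are due to Miyazawa \cite{Miyazawa}. Our way of regluing $(\text{knot exterior})\times S^1$ comes from Litherland \cite{Litherland} and Plotnick \cite{Plotnick}.

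\subsubsection*{Outline of paper} Section \ref{sec:background} collects the results we quote. In Section \ref{sec:block} we build the block, identify its double cover, and compute its degree. Section \ref{sec:sums} describes what summing with the block does to the homeomorphism type, to the universal cover, and to the degree. The theorems above are proved in Section \ref{sec:actions}.

\section{Background}\label{sec:background}

\subsubsection*{Conventions} Manifolds and actions are smooth, and manifolds are connected and oriented, unless we say otherwise. Group actions on $4$--manifolds preserve orientation. We write $S^1=\R/\Z$, and $W-\nu A$ for the complement of an open tubular neighborhood of $A$. We often use that homotopic embedded circles in a $4$--manifold are isotopic, and that removing a circle does not change $\pi_1$.

\subsection{Topological tools} We need two results from Freedman's theory.

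\begin{theorem}[{\cite[Sections 7.1, 9.3 and 11.1]{FQ}}]\label{thm:Freedman}
\leavevmode
\begin{enumerate}[(i)]
\item Every integral homology $3$--sphere $Y$ bounds a compact, contractible, topological $4$--manifold $\Delta$, and every orientation-preserving homeomorphism of $Y$ extends to a homeomorphism of $\Delta$.
\item A compact, topological, $5$--dimensional $s$--cobordism with finite fundamental group, which is a product along the boundary, is homeomorphic to a product relative to the boundary.
\end{enumerate}
\end{theorem}

\subsection{$\Z_2$--construction}\label{sec:Z2}

Let $W$ be a compact $4$--manifold, and let $\Phi$ be a free, orientation-reversing involution of its possibly disconnected boundary. Exchanging the two halves of the \emph{double} $W\cup_\Phi W$ is a free, orientation-preserving involution. The quotient, which is $W$ with each $x\in\partial W$ identified to $\Phi(x)$, is the \emph{$\Z_2$--construction} of $(W,\Phi)$. In \cite{BSS1, AM}, $W$ is the exterior of a square zero surface $\Sigma$ and $\Phi=r\times a$ on $\Sigma\times S^1$, where $r$ is an orientation-reversing involution and $a$ is the antipodal map. We use that case in Section \ref{sec:symp}, and the case of a cylinder in Section \ref{sec:block}.

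A closed $4$--manifold with order two $\pi_1$ has \emph{$w_2$--type $(iii)$} when its universal cover is spin and it is not. The deck involution preserves the unique spin structure of the cover, and a lift to the spin bundle has square $\pm 1$. If the square were $+1$, the spin structure would descend. So for $w_2$--type $(iii)$, the lift has square $-1$.

\subsection{Twist-roll spun knots}\label{sec:spun}

Let $J\subset S^3$ be a knot with exterior $E_J$, meridian $m$ and Seifert longitude $\ell$. Remove a trivial ball-arc pair from $(S^3,J)$ to get $(B^3,J^\circ)$. The exterior of the arc $J^\circ$ is again $E_J$, and $A=\partial E_J\cap \partial B^3$ is an annulus with core $m$. For $v=am+b\ell$, let $f_v$ be the diffeomorphism of $B^3$ given by $(x,h)\mapsto (x+hv,h)$ on a collar $\partial E_J\times[0,1]\subset E_J$, suitably smoothed, and by the identity elsewhere. The \emph{$a$--twist $b$--roll spin} of $J$ \cite{Litherland} is the $2$--knot $R_v$ given by
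\begin{equation}\label{eq:spin}
(S^4,R_v)=\big((B^3,J^\circ)\times_{f_v}S^1\big)\cup\big((\partial B^3,\partial J^\circ)\times D^2\big).
\end{equation}
Sign conventions for $a$ and $b$ will play no role. By Gluck \cite{Gluck}, gluing $D^2\times S^2$ to the exterior of a $2$--knot by any diffeomorphism gives either $S^4$ or the Gluck twist of that knot.

\begin{theorem}[Naylor and Schwartz \cite{NS}]\label{thm:NS}
If $J$ has unknotting number one, then the Gluck twist of every twist-roll spin of $J$ is diffeomorphic to $S^4$.
\end{theorem}

\begin{theorem}[Zeeman \cite{Zeeman}]\label{thm:Zeeman}
Let $Y$ be the double cover of $S^3$ branched along a knot $K$, with covering involution $\tau$. The exterior of the $2$--twist spin of $K$ is the mapping torus of $\tau$ on the complement of an invariant open ball about a fixed point.
\end{theorem}

\subsection{Real Seiberg--Witten machinery}\label{sec:real}

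This theory was introduced by Tian and Wang \cite{TW}, and developed for free involutions by Nakamura \cite{Nakamura}. We use it in the form given in \cite{Miyazawa, Baraglia1}.

Let $\iota$ be an involution of $M$. A \emph{Real spin$^c$ structure} $\s$ is a spin$^c$ structure together with an anti-linear involutive lift of $\iota$ to the spinor bundles, compatible with Clifford multiplication. When $\iota$ is free, the isomorphism classes of these, if there are any, form a torsor over $H^2(M/\iota;\Z_-)$, where $\Z_-$ is the local system of the double cover \cite[Section 2]{Baraglia1}. A spin structure with a lift of $\iota$ of square $-1$ is a \emph{Real spin structure}. Composing the lift with charge conjugation makes it a Real spin$^c$ structure.

Suppose $M$ is a closed $4$--manifold and $\iota$ acts trivially on $H^1(M;\R)$. Let $b^+_-(M)$ be the dimension of the $(-1)$--eigenspace of $\iota$ on $H^+(M;\R)$, and set $d(\s)=(c_1(\s)^2-\sigma(M))/8$. We call $\s$ \emph{balanced} if $d(\s)=b^+_-(M)$. In this case, the Real Bauer--Furuta invariant is a stable map between spheres of equal dimension. We write $\deg(M,\s)\in\Z_{\geq 0}$ for the absolute value of its degree.

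\begin{definition}\label{def:delta}
The integer $\delta(M,\iota)\geq 0$ is the greatest common divisor of the numbers $\deg(M,\s)$, taken over all balanced Real spin$^c$ structures. It is zero if there are none.
\end{definition}

By construction, $\delta$ is preserved by orientation-preserving equivariant diffeomorphisms. We will use the following computations. In the first, each manifold is a homology sphere with a unique Real spin$^c$ structure.

\begin{theorem}[Miyazawa {\cite[Theorem 1.8 and Section 4]{Miyazawa}}]\label{thm:Miyazawa}
The double cover of $S^4$ branched along the unknotted $2$--sphere has degree $1$. The double cover of $S^4$ branched along the $2$--twist spin of $P(-2,3,7)$ has degree $3$.
\end{theorem}

The second statement is the case $(a,b)=(2,0)$ of Miyazawa's computation for the $a$--twist $b$--roll spins of $P(-2,3,7)$ with $a+2b\equiv 2\bmod 4$.

\begin{theorem}[Baraglia \cite{Baraglia1}]\label{thm:Baraglia}
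Let $M$ be closed with $b_1(M)=0$, and let $\s$ be a balanced Real spin$^c$ structure with $d=d(\s)$ even and positive. Then $\deg(M,\s)\equiv 2\bmod 4$ in each of the following cases:
\begin{enumerate}[(i)]
\item $\s$ comes from a Real spin structure and $d=2$;
\item $b_2^+(M)=2d-1$ and the ordinary Seiberg--Witten invariant of $\s$ is odd.
\end{enumerate}
\end{theorem}

Indeed, by \cite[Proposition 1.9]{Baraglia1} the degree is, up to sign, twice an integer lift of the mod $2$ Real Seiberg--Witten invariant. That invariant equals $1$ by \cite[Theorem 1.6]{Baraglia1} in case (i), and by \cite[Theorem 1.7]{Baraglia1} in case (ii).

We also need a product formula. Give $S^1\times S^2$ the free involution $\iota_0(t,x)=(t+\frac12,x)$. A \emph{piece} is a compact $4$--manifold $W$ with an involution acting trivially on $H^1(W;\R)$, whose boundary is equivariantly diffeomorphic to $(S^1\times S^2,\iota_0)$. The two basic examples are
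\[
B=S^1\times D^3 \qquad\text{and}\qquad B'=D^2\times S^2,
\]
each with a half turn of its first factor. Their union is $S^4$, with the involution that fixes an unknotted sphere.

\begin{lemma}\label{lem:gluing}
Real spin$^c$ structures on two pieces can be glued along any orientation-reversing equivariant diffeomorphism of their boundaries. A piece $W$ with a balanced Real spin$^c$ structure $\s$ has a degree $\deg(W,\s)\in\Z_{\geq 0}$. If $M=W_1\cup W_2$ is a union of two pieces and $\s$ is balanced on both, then
\[
\deg(M,\s)=\deg(W_1,\s|_{W_1})\cdot\deg(W_2,\s|_{W_2}).
\]
The pieces $B$ and $B'$, with the structures restricted from $S^4$, have degree $1$ in either orientation.
\end{lemma}

\begin{proof}
The group $H^i(S^1;\Z_-)$ is $\Z_2$ for $i=1$ and is zero otherwise. It follows that $H^2((S^1\times S^2)/\iota_0;\Z_-)=0$. So $(S^1\times S^2,\iota_0)$ has only one Real spin$^c$ structure, the one restricted from $S^4$, and the first claim follows. This structure has $c_1=0$, so $d(\s)$ and the term ``balanced'' make sense on a piece.

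Since $\iota_0$ acts trivially on $H^1(S^1\times S^2;\R)$, the Real Floer spectrum of \cite[Definition 2.7]{Miyazawa} is defined. The product metric has positive scalar curvature, so the only solution is one non-degenerate reducible, and the spectrum is a sphere. The eta invariants which determine its dimension vanish, because a reflection of $S^2$ gives an orientation-reversing isometry commuting with $\iota_0$. Hence the spectrum is $S^0$. The relative invariant \cite[Definition 2.9]{Miyazawa} of a piece with a balanced structure is therefore a stable map between spheres of equal dimension, and we let $\deg(W,\s)$ be the absolute value of its degree.

Miyazawa's gluing theorem \cite[Theorem 2.12]{Miyazawa} says that the invariant of a union is the smash product of the two relative invariants, followed by the duality pairing of the Floer spectra. It applies whenever the two sides, their common boundary and their union are connected and have no anti-invariant real first cohomology, as is the case here. The duality pairing for $S^0$ has degree $\pm1$, which proves the formula.

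Applying the formula to $S^4=B\cup B'$ and using Theorem \ref{thm:Miyazawa} gives $\deg B=\deg B'=1$. Both pieces have orientation-reversing equivariant diffeomorphisms, so their orientations do not matter.
\end{proof}

\section{The building block}\label{sec:block}

All of our exotic actions come from the manifold in the following theorem, whose proof occupies this section.

\begin{theorem}\label{thm:block}
There is a closed $4$--manifold $X$, fibering over a circle with an integral homology sphere as fiber, and a section $c\subset X$, with the following properties. Let $C=X-\nu c$, and let $\wt C$ be its double cover, pulled back from the connected double cover of the base.
\begin{enumerate}[(i)]
\item Gluing $D^2\times S^2$ to $\wt C$ by any diffeomorphism of the boundaries gives $S^4$.
\item The quotient of $\pi_1(X)$ by the normal closure of $c^2$ has order two, and is generated by $c$.
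\item With its deck involution, $\wt C$ is a piece. It has exactly one Real spin$^c$ structure, which is balanced and has degree $3$.
\end{enumerate}
\end{theorem}

\subsection{An involution from the figure-eight knot}

Let $\beta=\sigma_1\sigma_2^{-1}$ in the three-strand braid group. From now on, $J$ is the closure of $\beta^2$, which is the figure-eight knot. A half turn $\rho$ about the braid axis preserves $J$. In the quotient $S^3/\rho\cong S^3$, the image $\bar J$ of $J$ is the closure of $\beta$, which is an unknot, and the branch set is its braid axis $L$.

Take $E_J$ to be invariant, and let $\bar m,\bar\ell$ be the meridian and Seifert longitude of $\bar J$. The linking number of $\bar J$ and $L$ is three, which is odd, so the preimage of $\bar\ell$ is connected. It bounds the preimage of a Seifert surface, so it is $\ell$. We may therefore identify $\partial E_J$ with $(\R m\oplus\R\ell)/(\Z m\oplus \Z\ell)$ in such a way that $\rho$ is translation by $\ell/2$. The projection sends $m$ to $\bar m$ and $\ell$ to $2\bar\ell$.

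Let $Y=E_J\cup U$ be the homology sphere given by $(-1)$--surgery on $J$. Here $U=S^1\times D^2$ has meridian $\mu=m-\ell$, and its boundary point $(u,e^{2\pi i w})$ is glued to $um+w\mu$. Since $\ell/2=m/2-\mu/2$, the involution $\rho|_{E_J}$ extends to an orientation-preserving involution $\tau$ of $Y$ by
\begin{equation}\label{eq:tau}
\tau(u,z)=(u+\tfrac12,-z)\qquad\text{for }(u,z)\in U.
\end{equation}

\begin{lemma}\label{lem:pretzel}
The map $Y\to Y/\tau$ is the double cover of $S^3$ branched along $P(-2,3,7)$, up to mirror image.
\end{lemma}

\begin{proof}
The involution $\tau$ is free on $U$, and $U/\tau$ is a solid torus with meridian $\bar m-2\bar\ell$. So $Y/\tau$ is $(-1/2)$--surgery on the unknot $\bar J$. This is $S^3$, and the branch set is obtained from $L$ by two right-handed full twists along $\bar J$.

The link $\bar J\cup L$ is the two-bridge link $6^2_2$ (see for instance \cite{Hironaka}), and the components of a two-bridge link can be exchanged by an isotopy. Hence $L$ is in turn the closure of $\beta$ with axis $\bar J$. The branch set is thus the closure of $\beta D^2$, where $D=(\sigma_1\sigma_2)^3=\sigma_1^2\sigma_2\sigma_1^2\sigma_2$ is the central full twist. Writing $\sim$ for conjugacy, we have
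\[
\beta D^2\sim D\,(D\sigma_2^{-1}\sigma_1)=D\,\sigma_1^2\sigma_2\sigma_1^3\sim D\,\sigma_1^5\sigma_2=\sigma_1^4(\sigma_1\sigma_2)^4 .
\]
The last braid is the usual presentation of $P(-2,3,7)$ as the $(3,4)$ torus knot with two extra full twists on two adjacent strands.
\end{proof}

\subsection{The $\Z_2$--construction and its double}

Let $X$ be the $\Z_2$--construction of the cylinder $Y\times[0,\frac12]$, with the boundary involution that exchanges $(y,0)$ and $(\tau y,\frac12)$. Then $X$ is the mapping torus of $\tau$, and the double is
\[
\wt X=Y\times S^1,\qquad \iota(y,t)=(\tau y,t+\tfrac12).
\]
We will work with two invariant circles in $\wt X$. Choose a fixed point $y_0$ of $\tau$, and set
\[
\wt c_0=\{y_0\}\times S^1,\qquad\qquad \wt c=\{((t,0),t): t\in S^1\}\subset U\times S^1 .
\]
The second circle runs diagonally along the core of $U$, and is invariant by (\ref{eq:tau}). The images $c_0$ and $c$ of these circles are sections of the fibration on $X$. Let $\wt C_0$ and $\wt C$ be the exteriors of $\wt c_0$ and $\wt c$, and let $C=\wt C/\iota$. We use $\wt c_0$ only to compute the degree. The reason for summing along $\wt c$ is the following.

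\begin{proposition}\label{prop:exterior}
The manifold $\wt C$ is diffeomorphic to the exterior of a twist-roll spin of the figure-eight knot.
\end{proposition}

\begin{proof}
Let $s$ be the class of the second factor of $E_J\times S^1$, so that $m,\ell,s$ is a basis for $H_1$ of the boundary $3$--torus. For a primitive class $y$, let $F(y)$ be the closed manifold obtained by gluing $T^2\times D^2$ to $E_J\times S^1$ with meridian $y$.

We first describe the exterior of $R_v$ in these terms. By (\ref{eq:spin}), it is the union of the mapping torus of $f_v|_{E_J}$ with $A\times D^2$. Now $f_v|_{E_J}$ is isotopic to the identity, through an isotopy which translates $\partial E_J$ once around $\pm v$. This identifies the mapping torus with $E_J\times S^1$, by a map which is linear on the boundary, fixes $m$, and sends the circles $\{pt\}\times\partial D^2$ to circles in the class $s\pm v$. We choose conventions so that the sign is positive. Let $A'$ be the annulus complementary to $A$ in $\partial E_J$. Adding $A'\times D^2$ completes $A\times D^2$ to $T^2\times D^2$, and so gives $F(s+v)$. Since $A'\times D^2\cong S^1\times D^3$ is a tubular neighborhood of its core, the exterior of $R_v$ is the exterior of a circle in $F(s+v)$ that is freely homotopic to $m$.

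On the other hand, $\wt X=F(\mu)$, and $\wt c$ is freely homotopic to a curve of class $m+s$ in the $3$--torus. Choose a smooth map $\theta\colon E_J\to S^1$ which is linear on the boundary, with degree one on $m$ and degree zero on $\ell$. Define a diffeomorphism of $E_J\times S^1$ by $\varphi(x,t)=(x,t-\theta(x))$. On the boundary, it acts by
\[
m\mapsto m-s,\qquad \ell\mapsto\ell,\qquad s\mapsto s.
\]
In particular,
\[
\varphi(\mu)=-(s+\ell-m)\qquad\text{and}\qquad \varphi(m+s)=m.
\]
So $\varphi$ extends to a diffeomorphism $\wt X\to F(s+\ell-m)$, which takes $\wt c$ to a circle freely homotopic to $m$. Homotopic circles are isotopic, so $\wt C$ is diffeomorphic to the exterior of $R_{\ell-m}$.
\end{proof}

\subsection{The degree of the block}

\begin{proposition}\label{prop:degree}
Each of $B$, $\wt C_0$ and $\wt C$ is a piece with exactly one Real spin$^c$ structure, which is balanced. In either orientation, $\deg \wt C=3$.
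\end{proposition}

\begin{proof}
Each of the three quotients fibers over a circle with acyclic fiber, so it has the cohomology of a circle, with both trivial and twisted coefficients. A framing of $c_0$ or $c$ lifts to an equivariant identification of $\nu\wt c_0$ or $\nu\wt c$ with $B$. It follows that all three manifolds are pieces, that each has at most one Real spin$^c$ structure, and that any such structure has $d=0=b^+_-$.

By Lemma \ref{lem:pretzel} and Theorem \ref{thm:Zeeman}, $X-\nu c_0$ is the exterior of the $2$--twist spin of $P(-2,3,7)$, for one of the orientations of $X$. The double cover of $S^4$ branched along this $2$--knot is then $\wt C_0\cup B'$. Its Real spin$^c$ structure restricts to one on $\wt C_0$, and Theorem \ref{thm:Miyazawa} and Lemma \ref{lem:gluing} give $\deg\wt C_0=3$.

Extend this structure over $\wt X=\wt C_0\cup B$, and restrict it to $\wt C$. Since we also have $\wt X=\wt C\cup B$, two more applications of Lemma \ref{lem:gluing} give
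\[
\deg \wt C=\deg \wt X=\deg\wt C_0=3 .
\]
Finally, $(y,t)\mapsto(y,-t)$ is an orientation-reversing equivariant diffeomorphism of $\wt C_0$, so the same computation holds for the other orientation of $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:block}]
The figure-eight knot has unknotting number one, so (i) follows from Proposition \ref{prop:exterior} and Theorem \ref{thm:NS}. By (i), surgery on $\wt c$ makes $\wt X$ simply--connected. Thus $c^2$, which is represented by $\wt c$, normally generates the index two subgroup $\pi_1(\wt X)$ of $\pi_1(X)$. The loop $c$ lies outside this subgroup, which proves (ii). Part (iii) is Proposition \ref{prop:degree}.
\end{proof}

\section{Equivariant sums with the block}\label{sec:sums}

Let $Z$ be a compact $4$--manifold, and let $\gamma$ be an embedded circle in its interior which has order two in $\pi_1(Z)$. Choose an orientation-reversing bundle isomorphism $\nu c\to\nu\gamma$, and use it to form
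\[
Z(\gamma)=(Z-\nu\gamma)\cup C .
\]
The results below hold for any such choice. In this section we use the operation $Z\mapsto Z(\gamma)$ to establish a general criterion.

\begin{theorem}\label{thm:criterion}
Let a finite group $G$ act freely on a closed, simply--connected $4$--manifold $M$. If $\delta(M,g)\neq0$ for some $g\in G$ of order two, then the action has infinitely many exotic copies.
\end{theorem}

\subsection{The homeomorphism type}

\begin{proposition}\label{prop:homeo}
The inclusion of $Z-\nu\gamma$ into $Z(\gamma)$ induces an isomorphism $\pi_1(Z)\cong\pi_1(Z(\gamma))$. If this group is finite, then the isomorphism is induced by a homeomorphism $Z\to Z(\gamma)$ which is the identity on the boundary.
\end{proposition}

\begin{proof}
By the Seifert--van Kampen theorem, $\pi_1(Z(\gamma))$ is the quotient of $\pi_1(Z)*\pi_1(X)$ by the relation $\gamma=c$. This relation forces $c^2=1$. By Theorem \ref{thm:block}(ii), we may then replace $\pi_1(X)$ by $\langle c\mid c^2\rangle$, and the first claim follows.

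By Theorem \ref{thm:Freedman}(i), $\tau$ extends to a homeomorphism of a contractible manifold $\Delta$ bounded by $Y$. We do not need the extension to be an involution. Its mapping torus $V$ is a topological $5$--manifold with boundary $X$, and the inclusion $\nu c\subset V$ is a homotopy equivalence because $c$ is a section. Set
\[
W=(Z\times[0,1])\cup_{\nu\gamma\times\{1\}=\nu c}V .
\]
This is a cobordism from $Z$ to $Z(\gamma)$, and it is a product along $\partial Z$. The inclusion $Z\subset W$ is a homotopy equivalence. Its Whitehead torsion is the image of the torsion of $(V,\nu c)$, which lies in $\mathrm{Wh}(\Z)=0$. By the first claim, $Z(\gamma)\subset W$ induces an isomorphism on $\pi_1$, so it is a homotopy equivalence by Poincar\'e--Lefschetz duality with $\Z[\pi_1]$ coefficients. Hence $W$ is an $s$--cobordism, and Theorem \ref{thm:Freedman}(ii) applies.
\end{proof}

\subsection{The universal cover}

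By Proposition \ref{prop:homeo} and Theorem \ref{thm:block}(ii), the map $\pi_1(C)\to\pi_1(Z(\gamma))$ has image $\langle\gamma\rangle$ and kernel $\pi_1(\wt C)$. So the universal cover of $Z(\gamma)$ is obtained from that of $Z$ by replacing a neighborhood of each circle over $\gamma$ with a copy of $\wt C$. The next lemma shows that such a replacement has no effect on the underlying manifold.

\begin{lemma}\label{lem:absorb}
Let $\alpha$ be a null-homotopic embedded circle in the interior of a $4$--manifold $Q$. For any gluing map, $(Q-\nu\alpha)\cup\wt C$ is diffeomorphic to $Q$ as an oriented manifold.
\end{lemma}

\begin{proof}
The circle $\alpha$ is isotopic to a round circle in a small ball, so $Q-\nu\alpha\cong Q\#(D^2\times S^2)$. The union is therefore the connected sum of $Q$ with $(D^2\times S^2)\cup\wt C$, and the latter is $S^4$ by Theorem \ref{thm:block}(i).
\end{proof}

\subsection{The degree}

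\begin{proposition}\label{prop:triple}
Let $\iota$ be an involution of a closed, simply--connected $4$--manifold $M$, and let $\alpha$ be an invariant embedded circle which misses the fixed set. Let $(M',\iota')$ be obtained by gluing $\wt C$ equivariantly to $M-\nu\alpha$. Then $\delta(M',\iota')=3\,\delta(M,\iota)$.
\end{proposition}

\begin{proof}
A framing of $\alpha/\iota$ identifies $\nu\alpha$ with $B$. So $M^\circ=M-\nu\alpha$ is a piece, and
\[
M=M^\circ\cup B,\qquad M'=M^\circ\cup\wt C .
\]
By Lemma \ref{lem:gluing}, every Real spin$^c$ structure on $M^\circ$ extends over both $M$ and $M'$. Suppose $\s$ on $M$ and $\s'$ on $M'$ have the same restriction $\s^\circ$. Since $B$ and $\wt C$ are homology circles, the numbers $c_1^2$, $\sigma$ and $b^+_-$ agree on $M$, $M^\circ$ and $M'$. Thus if one of $\s,\s^\circ,\s'$ is balanced, then all three are. In that case, Lemma \ref{lem:gluing} and Proposition \ref{prop:degree} give
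\[
\deg(M,\s)=\deg(M^\circ,\s^\circ)\qquad\text{and}\qquad \deg(M',\s')=3\deg(M^\circ,\s^\circ).
\]
So the set of degrees of $(M',\iota')$ is three times the set of degrees of $(M,\iota)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Let $Z=M/G$, identify $\pi_1(Z)$ with $G$, and let $\gamma$ be an embedded circle representing $g$. Let $M'$ be the universal cover of $Z(\gamma)$. By Proposition \ref{prop:homeo}, $G$ acts freely on $M'$, and $M'$ is equivariantly homeomorphic to $M$. Applying Lemma \ref{lem:absorb} to the circles over $\gamma$, one at a time, shows that $M'$ is diffeomorphic to $M$, and so is each intermediate manifold.

We claim that $\delta(M',g)=3^k\delta(M,g)$, where $2k$ is the order of the centralizer of $g$. The circles over $\gamma$ correspond to the cosets $h\langle g\rangle$, and $g$ preserves such a coset exactly when $h$ commutes with $g$. So $k\geq1$ of the circles are invariant under $g$, and the others are exchanged in pairs. First make the replacements along the invariant circles. On each new copy of $\wt C$, the element $g$ acts as the deck involution, so $\delta$ is multiplied by $3^k$ by Proposition \ref{prop:triple}. Next make the replacements along the exchanged pairs. Such a pair lies in a simply--connected manifold, so it projects to one null-homotopic circle in the quotient by $g$. By Lemma \ref{lem:absorb}, the replacement preserves the oriented diffeomorphism type of that quotient. It therefore preserves the universal cover together with its deck involution, and does not change $\delta$. This proves the claim.

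Repeating the construction gives free actions of $G$ on $M$, indexed by $n\geq0$ and all topologically conjugate, for which $g$ has invariant $3^{kn}\delta(M,g)$. Consider the largest value of $\delta$ over all elements of order two in $G$ and both orientations of $M$. This number is unchanged by smooth conjugacy and by automorphisms of $G$, and it tends to infinity with $n$. So infinitely many of these actions are pairwise inequivalent.
\end{proof}

\section{Exotic actions}\label{sec:actions}

It remains to find involutions with $\delta\neq0$. For K3 this comes from the $w_2$--type of the quotient, and for symplectic manifolds it comes from the canonical class.

\subsection{The K3 surface}

\begin{lemma}\label{lem:K3}
Every free involution $\iota$ of the K3 surface has $\delta(K3,\iota)\neq0$.
\end{lemma}

\begin{proof}
The quotient has $e=12$ and $\sigma=-8$, so it has $b_2^+=1$, and $b^+_-(K3)=2$. By Rokhlin's theorem the quotient is not spin, so it has $w_2$--type $(iii)$. As we saw in Section \ref{sec:Z2}, this makes the spin structure $\s$ of K3 a Real spin structure. It has $d(\s)=16/8=2$, so it is balanced, and $\deg(K3,\s)\equiv2\bmod 4$ by Theorem \ref{thm:Baraglia}(i).
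\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:K3}]
Every diffeomorphism of K3 preserves orientation, since the signature is non-zero. If $G$ acts freely, then $|G|$ divides $\sigma(K3)=-16$, so a non-trivial $G$ contains an involution. The first statement now follows from Lemma \ref{lem:K3} and Theorem \ref{thm:criterion}.

For the second, let $Z_0$ be the Enriques surface, and set $Z_{n+1}=Z_n(\gamma_n)$, where $\gamma_n$ generates $\pi_1(Z_n)$. By Proposition \ref{prop:homeo} and Lemma \ref{lem:absorb}, each $Z_n$ is homeomorphic to $Z_0$ and is covered by the standard K3 surface. By Proposition \ref{prop:triple}, the deck involutions satisfy $\delta(K3,\iota_n)=3^n\delta(K3,\iota_0)$. These numbers are distinct, so the $Z_n$ are pairwise non-diffeomorphic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Einstein}]
The manifold $Z_n$ has $2e=3|\sigma|=24$ and order two $\pi_1$. If it had an Einstein metric, it would be diffeomorphic to an Enriques surface by Hitchin's theorem \cite{Hitchin}. If it had a complex structure, its universal cover would be a complex surface diffeomorphic to K3, and hence a K3 surface \cite[Chapter VII]{FM}. Then $Z_n$ would again be an Enriques surface. In both cases $Z_n$ would be diffeomorphic to $Z_0$, which forces $n=0$.
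\end{proof}

\subsection{Symplectic $\Z_2$--constructions}\label{sec:symp}

\begin{proof}[Proof of Theorem \ref{thm:symplectic}]
Let $\iota$ be a free anti-symplectic involution of $M$, and write $b=b_2^+(M/\iota)$. Since $e+\sigma$ is multiplicative under covers, $b_2^+(M)=2b+1$. So $b$ is odd and $b^+_-(M)=b+1$.

An invariant metric determines a compatible almost complex structure, which is reversed by $\iota$. The map $\psi\mapsto\overline{\iota^*\psi}$ on $(0,*)$--forms then makes the canonical spin$^c$ structure $\s$ Real \cite{TW}. From $c_1(\s)^2=2e+3\sigma$ we get $d(\s)=(e+\sigma)/4=b+1$. So $\s$ is balanced, $d(\s)$ is even and positive, and $b_2^+(M)=2d(\s)-1$. The Seiberg--Witten invariant of $\s$ is $\pm1$ by Taubes \cite{Taubes}. Theorem \ref{thm:Baraglia}(ii) gives $\delta(M,\iota)\neq0$, and Theorem \ref{thm:criterion} finishes the proof.
\end{proof}

\begin{example}
Let $\Sigma$ be a square zero symplectic surface in a closed symplectic $4$--manifold $(N,\omega)$, with simply--connected complement. The double along $\Sigma$, with gluing map $r\times a$, is simply--connected. Its involution can be taken to be anti-symplectic, as is also observed in \cite{BSS2}. To see this, identify a neighborhood of $\Sigma$ with a symplectic product $\Sigma\times D^2_\epsilon$, using Moser's theorem to arrange that $r$ reverses the area form of $\Sigma$. In polar coordinates on the disk,
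\[
(x,\varrho,\vartheta)\mapsto\big(r(x),\sqrt{\epsilon^2-\varrho^2},\vartheta+\pi\big)
\]
is a free anti-symplectic involution of the punctured neighborhood. Using it to glue $(N-\Sigma,\omega)$ to $(N-\Sigma,-\omega)$ gives a symplectic form on the double, which changes sign when the halves are exchanged.

So Theorem \ref{thm:symplectic} applies whenever the $\Z_2$--construction has odd $b_2^+$. For instance, in \cite[Section 5.2]{AM} the elliptic surface $E(2k+2)$, for $k\geq1$, is the double for a $\Z_2$--construction with intersection form $(k+1)(-E_8)\oplus(2k+1)H$. Together with Theorem \ref{thm:K3}, this shows that every $E(2n)$ with $n\geq 1$ has a free involution with infinitely many exotic copies.
\end{example}

\subsection{Involutions with a fixed surface}

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
Let $S$ be the fixed surface. Both $M-\nu S$ and $M$ are simply--connected, and $Z=(M-\nu S)/\iota$ is a compact manifold with order two $\pi_1$. Let $\gamma$ generate $\pi_1(Z)$, and let $(M',\iota')$ be obtained by gluing $\nu S$ back to the universal cover of $Z(\gamma)$. The homeomorphism of Proposition \ref{prop:homeo} lifts to an equivariant homeomorphism of the universal covers. On each boundary component, the lift is either the identity or $\iota$, so it extends equivariantly over $\nu S$. Thus $(M',\iota')$ is equivariantly homeomorphic to $(M,\iota)$.

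By Lemma \ref{lem:absorb}, $M'$ is diffeomorphic to $M$, and by Proposition \ref{prop:triple}, $\delta(M',\iota')=3\delta(M,\iota)$. The pair $(M',\iota')$ again satisfies the hypotheses of the theorem. Iterating gives topologically conjugate involutions of $M$ with unbounded $\delta$, and we conclude as in the proof of Theorem \ref{thm:criterion}.
\end{proof}

\begin{remark}
Our arguments need a non-zero degree, and they say nothing about free involutions whose quotient has even $b_2^+$, such as those on $S^2\times S^2$. We also do not know whether any $Z_n$ with $n\geq1$ admits a symplectic form.
\end{remark}

\end{document}
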